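# The full expansion of $\Delta_{h_m}\Delta_{e_k}e_n\big[X\frac{1-q^r}{1-q}\big]$, the pmaj conjecture, and the Delta square conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Adderio and Iraci interpreted one Schur coefficient of $\Delta_{h_m}\Delta_{e_k}e_n[X(1-q^r)/(1-q)]$ using parallelogram polyominoes. We give a positive formula for the whole symmetric function, for all values of the parameters. The case $r=1$ proves their pmaj conjecture. From the limit $r\to0$ we deduce the generalized Delta square conjecture of D'Adderio, Iraci and Vanden Wyngaerd.

## 1. Introduction

Let $\widetilde H_\mu$ be the modified Macdonald polynomials and $B_\mu=\sum_{c\in\mu}q^{a'(c)}t^{l'(c)}$. The operators $\Delta_f$ and $\Delta'_f$ multiply $\widetilde H_\mu$ by $f[B_\mu]$ and $f[B_\mu-1]$ respectively, and $\nabla=\Delta_{e_n}$ in degree $n$. Write $[r]=[r]_q=(1-q^r)/(1-q)$ and $(x)_w=\prod_{i=0}^{w-1}(1-xq^i)$.

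### Previous results

The main theorem of D'Adderio and Iraci [DI, Theorem 3.3] interprets the scalar product with $e_n$ of
$$\Delta_{h_m}\Delta_{e_k}e_n\big[X[r]\big].\tag{1}$$
It yields the $\langle\,\cdot\,,h_ah_b\rangle$ case of the Delta conjecture [HRW]. They also conjectured a formula for $\Delta_{h_m}\Delta'_{e_{n-k-1}}e_n$ using the statistic pmaj [DI, Conjecture 4.1]. The strongest related results I know are the following.

- The hook coefficients of (1) were interpreted in [DIV1]. The whole function was interpreted for $k=n$ in [DIV3].
- The rise Delta conjecture was proved in [DM], and its extension with $\Delta_{h_m}$ in [BHMPS]. The valley versions and the Theta conjecture were recently proved in [BGLQZ]. These results give (dinv, area) formulas for (1) at $r=1$.
- The pmaj conjecture holds for $m=k=0$, by the shuffle theorem [CM] and the Loehr–Remmel bijection [LR].
- The function $\Delta_{h_m}\Delta_{e_k}\omega(p_n)$ is a normalized limit of (1) as $r\to0$. The generalized Delta square conjecture [DIV2] predicts its expansion. It is known for undecorated paths [S, DIV3] and for hook coefficients [DIV2]. A different, fall-decorated version is proved in [Sq].

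To my knowledge, both the pmaj conjecture and the Delta square conjecture of [DIV2] have remained open, even for $m=0$.

### New results

A *labelled $r$-polyomino* with $d$ rows consists of:

- a vector $\epsilon\in\{0,1\}^d$, which defines $\gamma_i=r+\epsilon_1+\dots+\epsilon_{i-1}$;
- columns $1\le c_1\le\dots\le c_d$ with $c_i\le\gamma_i$;
- integer labels $\ell_i\ge0$, with $\ell_i<\ell_{i+1}$ if $c_i=c_{i+1}$, and $\ell_i>0$ if $c_i\le r$.

Row $i$ occupies columns $c_i,\dots,\gamma_i$ and carries $\ell_i$ in its leftmost cell. Put $\operatorname{area}=\sum_i(\gamma_i-c_i)$ and $x^P=\prod_{\ell_i>0}x_{\ell_i}$.

To define pmaj, write down the labels in $d$ steps. At step $i$ the columns $1,\dots,\gamma_i$ are *open*, and their unwritten labels are *available*. Write the largest available label that is at most the previously written one. If there is none, or if $i=1$, write the largest available label. Then pmaj is the major index of the reversed word. Equivalently, each letter contributes the number of strict ascents before it.

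**Theorem A.** For $n,r\ge1$ and $m,k\ge0$,
$$\Delta_{h_m}\Delta_{e_k}e_n\big[X[r]\big]=\sum_Pq^{\operatorname{area}(P)}t^{\operatorname{pmaj}(P)}x^P,$$
summed over labelled $r$-polyominoes with $n$ positive labels, $m$ zero labels and $\sum_i\epsilon_i=m+k$.

Next consider north-east lattice paths from $(0,0)$ to $(n+m,n+m)$ that end with an east step. Let the $i$th north step start on $y=x+a_i$. The *shift* is $h=-\min a_i$, and a *rise* is an index $i\ge2$ with $a_i>a_{i-1}$.

Label the north steps by integers $\ell_i\ge0$, strictly increasing up each column, with exactly $m$ zeros. Require that some step with $a_i=-h$ has a positive label, and that $\ell_1>0$ if $a_1=0$. Decorate $k$ rises. Call the resulting set $\mathrm{SQ}(m,n)^{*k}$, and define
$$\operatorname{area}=\sum_{i\text{ undecorated}}(a_i+h),$$
$$\operatorname{dinv}=\#\{i<j:a_i=a_j,\ \ell_i<\ell_j\}+\#\{i<j:a_i=a_j+1,\ \ell_i>\ell_j\}+\#\{i:a_i<0,\ \ell_i>0\}.$$
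The elements of shift $0$ are the decorated partially labelled Dyck paths, denoted $\mathrm{PLD}(m,n)^{*k}$. Their pmaj is computed as above with $\gamma_i=i$.

**Theorem B** (the pmaj conjecture of [DI], whose $n+1$ is our $n$)**.** For $m\ge0$ and $n>k\ge0$,
$$\Delta_{h_m}\Delta'_{e_{n-k-1}}e_n=\sum_{P\in\mathrm{PLD}(m,n)^{*k}}q^{\operatorname{area}(P)}t^{\operatorname{pmaj}(P)}x^P.$$

**Theorem C** (the generalized Delta square conjecture of [DIV2])**.** For $m\ge0$ and $n>k\ge0$,
$$\frac{[n-k]_t}{[n]_t}\,\Delta_{h_m}\Delta_{e_{n-k}}\omega(p_n)=\sum_{P\in\mathrm{SQ}(m,n)^{*k}}q^{\operatorname{dinv}(P)}t^{\operatorname{area}(P)}x^P.$$

The external inputs are standard facts on Macdonald polynomials and Cherednik operators, and the Garsia–Mellit five-term relation. We do not assume the shuffle theorem or any Delta theorem.

Several ideas are borrowed. The substitution $X\mapsto(q-1)X$ is used as in [CM, BGLQZ]. Specializing to geometric strings is the "fusion" of lattice models; compare [GW]. The products below are schedule formulas in the style of [HL, LR, HS]. Turning a largest label into a zero label comes from [DIV3], and comparing shifts comes from [S].

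## 2. A product formula

Put
$$\mathcal E(u)=\sum_ku^k\Delta_{e_k},\qquad \mathcal H(y)=\sum_my^m\Delta_{h_m}=\mathcal E(-y)^{-1},\qquad E_r=\sum_ne_n\big[X[r]\big]=\prod_i(-x_i)_r.$$
Fix $N\ge2$ and extend the variables $x_1,\dots,x_N$ by $x_{p+N}=tx_p$. A *content* is a finitely supported sequence $g=(g_p)_{p\ge1}$ of nonnegative integers. With $g_p=0$ for $p\le0$, set
$$L_p=g_{p-N+1}+\dots+g_{p-1},\qquad R_p=L_{p+N}=g_{p+1}+\dots+g_{p+N-1}.$$
Let $C(w,j)=(q^w)_j/(q)_j$ and $W_j(w;x)=(ux)^jC(w,j)(-x)_w$. The $q$-binomial theorem gives
$$\sum_jW_j(w;x)=\frac{(-x)_w}{(ux)_w}.\tag{2}$$
With $\chi$ the indicator function, define
$$S_r=\sum_g\prod_{p\ge1}W_{g_p}\big(L_p+r\chi(p\le N);x_p\big),\qquad S_r^\circ=\sum_g\prod_{p\ge1}W_{g_p}\big(L_p+r\chi(p<N);x_p\big).$$
Since $W_j(0;x)=\delta_{j0}$, only contents supported in $[1,N|g|]$ contribute. So the coefficient of each power of $u$ is a polynomial.

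**Proposition 1.** For $r\ge1$, $\ (\mathcal E(u)E_r)(x_1,\dots,x_N)=S_r$.

*Proof.* **Step 1: a nonsymmetric version of $\mathcal E(u)$.** On polynomials in $z_1,\dots,z_M$, let $s_i$ exchange $z_i$ and $z_{i+1}$, and put
$$T_if=f+(z_{i+1}-qz_i)\frac{f-s_if}{z_i-z_{i+1}},\qquad \pi f=f(z_2,\dots,z_M,tz_1),$$
$$Y_i=q^{M-i}\,T_{i-1}\cdots T_1\,\pi\,T_{M-1}^{-1}\cdots T_i^{-1}.$$
Up to normalization and reversal of the variables, the $Y_i$ are the Cherednik operators for the Macdonald parameters $(t,q^{-1})$. We use three standard facts [M].

1. The $Y_i$ commute, and symmetric polynomials in them commute with $\pi$ and all $T_i$.
2. For symmetric $f$, the operator $f(Y)$ multiplies $P_\lambda(z;t,q^{-1})$ by $f(t^{\lambda_1},qt^{\lambda_2},\dots,q^{M-1}t^{\lambda_M})$.
3. The Knop–Sahi operator $\Phi=z_1\pi$ satisfies $Y_{i+1}\Phi=\Phi Y_i$ for $i<M$, and $Y_1\Phi=t\Phi Y_M$.

In our conventions, fact 3 follows directly from $T_iz_{i+1}T_i=qz_i$, $\pi z_i=z_{i+1}\pi$, $\pi z_M=tz_1\pi$, $\pi T_i=T_{i+1}\pi$ and $\pi^2T_{M-1}=T_1\pi^2$.

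Define the degree-preserving operator
$$\mathcal D=\exp\Big(\sum_{j\ge1}\frac{(-1)^{j-1}u^j}{j}\sum_{i=1}^M\frac{q^{(i-1)j}-Y_i^j}{1-t^j}\Big).$$
It fixes $1$ and commutes with $\pi$ and the $T_i$. Fact 3 gives $\mathcal D\Phi=\Phi(1+uY_M)\mathcal D$, that is,
$$\mathcal Dz_1=z_1(1+u\pi T_{M-1}\cdots T_1)\mathcal D.\tag{3}$$
Let $Z=z_1+\dots+z_M$. Since $\widetilde H_\mu[X]=q^{n(\mu')}J_{\mu'}[X/(1-q^{-1});t,q^{-1}]$, the polynomial $\widetilde H_\mu[(q-1)Z]$ is a multiple of $P_{\mu'}(z;t,q^{-1})$. By fact 2, the inner sum in $\mathcal D$ acts on it by $p_j[B_\mu]$. Hence, for every symmetric function $f$,
$$\mathcal D\big(f[(q-1)Z]\big)=(\mathcal E(u)f)[(q-1)Z].\tag{4}$$

**Step 2: a recursion.** For $v=(v_1,\dots,v_M)$ put
$$F(v)=\prod_i\frac{1+v_iz_i}{1+z_i},\qquad G(v)=\mathcal DF(v).$$
Thus $F(q^r,\dots,q^r)=E_r[(q-1)Z]$. The operator $T_i$ is linear over series symmetric in $z_i,z_{i+1}$. It fixes $1$ and sends $z_{i+1}$ to $qz_i$. So, acting in positions $i,i+1$,
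$$T_iG(\dots,0,a,\dots)=G(\dots,qa,0,\dots).\tag{5}$$
Write $v'=(v_2,\dots,v_M)$. We have $(1+z_1)F(0,v')=F(1,v')=\pi F(v',1)$. Applying $\mathcal D$ and using (3) and (5) gives
$$(1+z_1)G(0,v')+uz_1\,\pi G(qv',0)=G(1,v')=\pi G(v',1).$$
Since $G(v)=v_1G(1,v')+(1-v_1)G(0,v')$, we obtain
$$G(v)=\frac{1+v_1z_1}{1+z_1}\,\pi G(v',1)+\frac{u(v_1-1)z_1}{1+z_1}\,\pi G(qv',0).\tag{6}$$

**Step 3: geometric strings.** Take $M=NJ$ and split the indices into $N$ blocks of length $J$. In block $a$, specialize the variables to $(q^{-J}x_a,\dots,q^{-1}x_a)$, and let $v$ consist of $h_a$ zeros followed by $J-h_a$ entries $q^{w_a}$. Call the resulting series $G_J(h;w;x)$.

Apply (6) $J$ times. Let $I\subseteq\{1,\dots,J\}$ be the set of times at which the second term is chosen, and let $j=|I|$. The entries of blocks $2,\dots,N$ are multiplied by $q^j$. The new last block has entry $0$ at $i\in I$, and entry $q^{\#\{i'\in I:i'>i\}}$ at $i\notin I$.

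This block arises from $(0^j,1^{J-j})$ by moves (5) inside the block. These moves do not change the specialized value, because $T_if-f$ is divisible by $z_{i+1}-qz_i$. Therefore
$$G_J(h;w;x)=\sum_jW_j^{J,h_1}(w_1;x_1)\;G_J(h_2,\dots,h_N,j;\ w_2+j,\dots,w_N+j,0;\ x_2,\dots,x_{N+1}).\tag{7}$$
Here $W_j^{J,h}(w;x)$ is the sum, over $|I|=j$, of the products of coefficients from (6). It is divisible by $x^j$ and has constant term $\delta_{j0}$.

**Step 4: the limit $J\to\infty$.** We may take $q,t$ to be algebraically independent real numbers with $q>1$. Limits are taken coefficientwise. For $J>h$, separating the last application of (6) gives
$$(1+x)W_j^{J,h}(w;qx)=(1+q^{w+j}x)W_j^{J-1,h}(w;x)+ux(q^{w+j-1}-1)W_{j-1}^{J-1,h}(w;x).\tag{8}$$
Let $c^J_{j,d}$ be the coefficient of $x^d$ in $W^{J,h}_j$. By (8), $q^dc^J_{j,d}-c^{J-1}_{j,d}$ is a fixed linear combination of coefficients of lower degree. Since $q^d>1$ for $d\ge1$, induction on $d$ shows that $c^J_{j,d}$ converges. The limit is the unique solution of (8) without superscripts that has constant terms $\delta_{j0}$.

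The series $W_j(w;x)$ is such a solution: both sides equal $q^j(1+q^wx)W_j(w;x)$. So $W_j^{J,h}\to W_j$ for every fixed $h$.

Now iterate (7) from $h=(0,\dots,0)$, $w=(r,\dots,r)$, modulo terms of degree $>d$ in $x$. The successive values $g_1,g_2,\dots$ of $j$ have sum at most $d$, so $N$ consecutive zeros occur within $N(d+1)$ steps. From then on $v=(1,\dots,1)$ and $G=1$. By (4),
$$(\mathcal E(u)E_r)\big[(1-q^{-J})(x_1+\dots+x_N)\big]\equiv\sum_{|g|\le d}\ \prod_{p=1}^{N(d+1)}W_{g_p}^{J,\,g_{p-N}}\big(L_p+r\chi(p\le N);x_p\big),$$
where $g$ is supported in $[1,N(d+1)]$. This index set is finite and independent of $J$. Letting $J\to\infty$ finishes the proof. ∎

**Proposition 2.** For $r\ge1$, $\ (\mathcal H(ux_N)\mathcal E(u)E_r)(x_1,\dots,x_{N-1})=S_r^\circ$.

*Proof.* Let $\tau_zf=f[X+z]$. The five-term relation ([GM, Theorem 1.1], restated in [DR, §1] with a signed $\nabla$) says
$$\mathcal E(u)^{-1}\tau_z\,\mathcal E(u)\,\tau_z^{-1}=\sum_j(uz)^j\,\nabla^{-1}h_j^\perp\nabla.$$
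Since $\tau_zE_r=(-z)_rE_r$, there is a series $K_r(y)$, independent of $u$ and $z$, such that
$$\tau_z\mathcal E(u)E_r=(-z)_r\,\mathcal E(u)K_r(uz).$$
Write $x'=(x_1,\dots,x_{N-1})$. By Proposition 1, the left side evaluated at $x'$ is $S_r(z,x')$. Splitting off the factor $p=1$ in the definition of $S_r$ and cancelling $(-z)_r$, we get
$$(\mathcal E(u)K_r(uz))(x')=\sum_j(uz)^jC(r,j)\,S^\circ_{r+j}(x',tz).\tag{9}$$
Each coefficient of a power of $u$ is a polynomial in $z$, so we may set $z=-1/t$. In $S_i^\circ(x',-1)$, the factor $(1)_{L_N}$ vanishes unless $g_1=\dots=g_{N-1}=0$, and this forces $g=0$. Thus $S_i^\circ(x',-1)=E_i(x')$. As $N$ is arbitrary, putting $u=-ty$ yields
$$K_r(y)=\mathcal H(ty)\sum_jy^jC(r,j)E_{r+j}.$$
Substitute this into (9). The differences $\delta_i=S_i^\circ(x',tz)-(\mathcal H(tuz)\mathcal E(u)E_i)(x')$ satisfy
$$\delta_r=-\sum_{j\ge1}(uz)^jC(r,j)\,\delta_{r+j}\qquad\text{for all }r\ge1.$$
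By induction they are divisible by every power of $u$, so they vanish. ∎

## 3. Proofs of Theorems A and B

*Proof of Theorem A.* Restrict the labels to $0,\dots,N-1$ and give label $\ell$ the variable $x_{N-\ell}$. If a written letter $\ell$ has $a$ strict ascents before it, give it the *position* $p=N(a+1)-\ell$. Then $x_p=t^ax_{N-\ell}$ records both its label and its contribution to pmaj. The positions $p_1,p_2,\dots$ of the written letters weakly increase.

Give each of the first $r$ columns the *window* $[1,N-1]$. If $\epsilon_i=1$, give the column opened after step $i$ the window $[p_i,p_i+N-1]$. Assign to each label $\ell$ the integer congruent to $-\ell$ modulo $N$ in the window of its column.

By induction, after step $i$ all available labels are assigned integers in $[p_i,p_i+N-1]$. The algorithm then writes a label with the smallest assigned integer, and that integer is its position. Among equal available labels, we agree to write the leftmost first.

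Hence a polyomino determines the following data:

- a weakly increasing sequence $(p_i)$ and a vector $\epsilon$;
- for each $i$, a column open at step $i$ whose window contains $p_i$, with equal positions using strictly increasing columns.

Conversely, given such data, put each label in its column. The first $\gamma_i$ columns contain at least $i$ labels, so this is a labelled $r$-polyomino. If the first $i-1$ steps of the algorithm agree with the data, then the available positions lie among $p_i,p_{i+1},\dots$ and include $p_i$. So step $i$ agrees too, and the correspondence is a bijection. The area is the sum, over all letters, of the number of open columns to the right of the letter when it is written.

We now build the data for $p=1,2,\dots$ in turn, with weight $u$ for each $\epsilon_i=1$. Let $g_p=\#\{i:p_i=p,\ \epsilon_i=1\}$. When position $p$ is reached, the open columns whose windows contain $p$ are the last $L_p+r\chi(p<N)$ open columns.

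Let $\Psi_w$ enumerate the remaining copies of $p$ when $w$ columns are usable. The next copy, if there is one, has $f$ open columns to its right for some $0\le f<w$. It leaves $f$ usable columns, or $f+1$ if it opens a new one. So
$$\Psi_w=1+x_p\sum_{f=0}^{w-1}q^f(\Psi_f+u\Psi_{f+1}).$$
Thus $\Psi_0=1$ and $(1-ux_pq^w)\Psi_{w+1}=(1+x_pq^w)\Psi_w$. By (2), the part of $\Psi_w$ of degree $g_p$ in $u$ is $W_{g_p}(w;x_p)$.

The total enumerator is therefore $S_r^\circ$. In Proposition 2, take the coefficient of $x_N^mu^{m+k}$ and the terms of degree $n$ in $x_1,\dots,x_{N-1}$. The result is symmetric, so the reversal of the variables is harmless. Since $N$ is arbitrary, the theorem follows. ∎

*Proof of Theorem B.* Take $r=1$ and $d=n+m$. The entry $\epsilon_d$ affects no statistic, so it contributes a factor $1+u$. In positive degree $\mathcal E(u)=(1+u)\sum_ju^j\Delta'_{e_j}$. Hence $\Delta_{h_m}\Delta'_{e_{n-k-1}}e_n$ enumerates the $1$-polyominoes with $\epsilon_d=0$ and exactly $k$ zeros among $\epsilon_1,\dots,\epsilon_{d-1}$.

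For each $i<d$ with $\epsilon_i=0$, insert a marked empty column, opened after step $i$. This is a bijection onto partially labelled Dyck paths with $k$ marked empty columns, and it preserves pmaj.

Let $b_i$ be the number of labels in the first $i$ columns of the Dyck path, minus $i$. This counts the labels still waiting after step $i$. So the undecorated path has area $\sum b_i$, while the polyomino has area $\sum\epsilon_ib_i$.

Column $i+1$ is empty exactly when the $i$th and $(i+1)$st east steps are consecutive, and they then meet at height $b_i$ above the diagonal. A rise $j$ is a pair of consecutive north steps meeting at height $a_j$. At each height, a Dyck path has equally many vertices of these two kinds. Match them in order and transfer the marks to the rises. The area of the polyomino becomes the area of the decorated path. ∎

## 4. Proof of Theorem C

### 4.1. Words

Again restrict the labels to $0,\dots,N-1$, with variable $x_{N-\ell}$ for label $\ell$. The positive integer $p=N(l+1)-\ell$ is the *letter* of *level* $l$ and label $\ell$. A nonempty word $\sigma$ is *admissible* if $\sigma_{i+1}<\sigma_i+N$ for all $i$. Put
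$$\operatorname{inv}\sigma=\#\{i<j:0<\sigma_i-\sigma_j<N\},\qquad \operatorname{wt}\sigma=q^{\operatorname{inv}\sigma}\prod_ix_{\sigma_i},$$
$$\operatorname{cr}_c\sigma=\#\{i:\sigma_i\le c<\sigma_{i+1}\},\qquad \rho_c(\sigma)=\prod_{l\ge1}(1+st^{-l})^{\operatorname{cr}_{c+lN}\sigma}.$$
We say that $\operatorname{cr}_c$ counts crossings of the *cut* $c$.

Encode the $i$th north step of a square path by the letter of level $a_i+h$ and label $\ell_i$. Undecorated labelled paths of shift $h$ correspond bijectively to admissible words such that:

- the first letter has level $\le h$ and the last has level $\ge h$;
- the first letter is not $N(h+1)$;
- some letter is less than $N$.

Under this encoding, dinv is inv plus the number of positive labels of level $<h$. Rises into level $l$ are counted by $\operatorname{cr}_{lN}$. Summing over decorations, with weight $s$ for each, multiplies the weight by $\rho_0$.

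For a nonzero content $g$, let $j=\min g$ be the smallest index in its support. Put $x^g=\prod x_p^{g_p}$ and
$$\kappa(g)=\frac1{[g_j]}\prod_{p>j}C(L_p,g_p).$$

**Lemma 3.** (a) Let $\tau$ be admissible, with all letters less than $p$ and $L$ of them greater than $p-N$. The admissible words obtained by inserting $i$ copies of $p$, not at the beginning, have $\sum q^{\operatorname{inv}}=q^{\operatorname{inv}\tau}C(L,i)$.

(b) Let $j=\min g$ and $j\le c<j+N$. The admissible words of content $g$ with first letter $\le c$ have $\sum q^{\operatorname{inv}}=[g_j+\dots+g_c]\,\kappa(g)$.

*Proof.* (a) Runs of $p$ can be placed exactly after those $L$ letters. Each copy then creates $L-1,\dots,1,0$ inversions, according to its place.

(b) Deleting all copies of the largest letter preserves admissibility. The letters $\le c$ can be arranged arbitrarily, which gives the $q$-multinomial coefficient $\frac{[g_j+\dots+g_c]}{[g_j]}\prod_{j<p\le c}C(L_p,g_p)$. Insert the larger letters in increasing order using (a). ∎

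### 4.2. Removing the shift

Fix nonempty multisets of *lower* and *upper* letters on two consecutive levels, of sizes $i$ and $j$. Give an admissible arrangement the weight $q^{\operatorname{inv}}\zeta^{\#\text{rises}}$, where a rise is a lower letter followed by an upper one. Reversing a word and negating its letters preserves admissibility, inv and rises. We call this *mirror symmetry*.

**Lemma 4.** (a) The arrangements that start with a lower letter and have lower subword $\alpha$ have total weight $q^{\operatorname{inv}\alpha}U$, with $U$ independent of $\alpha$. Those that end with an upper letter and have upper subword $\beta$ have total weight $q^{\operatorname{inv}\beta}U'$, with $U'$ independent of $\beta$.

(b) Let $\Sigma$ be the total weight of arrangements starting with a lower letter, and $\Sigma'$ that of arrangements ending with an upper letter. Then $[j]\Sigma=[i]\Sigma'$.

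*Proof.* (a) By mirror symmetry it suffices to prove the first claim. Take consecutive letters $\alpha_1,\alpha_2$ of $\alpha$. They lie in a factor $\alpha_1\beta'\alpha_2\beta''$, where $\beta',\beta''$ are maximal, possibly empty, upper runs. Fix everything outside this factor, and fix the content $g$ of $\beta'\beta''$. We must show that the total weight of the factor, omitting the pair $(\alpha_1,\alpha_2)$ from inv, is symmetric in $\alpha_1,\alpha_2$.

This is clear if $g=0$. Otherwise the weight has the form $c_1\zeta+c_2\zeta^2$. The sum $c_1+c_2$ is symmetric by Lemma 3(a). For $e=1,2$, let $k_e$ count the letters of $g$ below $\alpha_e+N$. By Lemma 3(b),
$$c_1=\kappa(g)\big([k_1]q^{k_2}+[k_2]\big)=\kappa(g)[k_1+k_2],$$
which is also symmetric.

(b) Define a linear form $\lambda$ on the part of bidegree $(i,j)$ of the free algebra on $\mathsf a,\mathsf b$. On a monomial, it is $\sum q^{\operatorname{inv}}$ over all fillings, admissible or not, of the $\mathsf a$'s by the lower multiset and the $\mathsf b$'s by the upper one.

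Put $\mathsf d=(\mathsf{ba}-\mathsf{ab})/(q-1)$. Under $\lambda$, a factor $\mathsf d$ acts as a factor $\mathsf{ab}$ whose filling is required to be admissible. We claim that $\lambda$ respects the relations
$$\mathsf{da}=q\,\mathsf{ad},\qquad \mathsf{bd}=q\,\mathsf{db},$$
which are analogous to relations of the Dyck path algebra [CM]. For the first, fix the filling outside the three places concerned. Let these hold lower letters $\alpha\le\alpha'$ and an upper letter $\beta$.

- If $\beta<\alpha+N$, moving $\beta$ from the middle to the end removes one inversion in each filling.
- If $\alpha+N\le\beta<\alpha'+N$, the only fillings are $\alpha'\beta\alpha$ and $\alpha\alpha'\beta$, of weights $q$ and $1$.
- If $\beta\ge\alpha'+N$, there are no fillings.

The second relation follows by mirror symmetry.

Work in the completed quotient algebra. There $\mathsf c=\mathsf{ab}-\mathsf d=\mathsf{ba}-q\mathsf d$ is central. Put
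$$Q=(1-\mathsf a)(1-\mathsf b)-\zeta\mathsf d.$$
Writing $\zeta\mathsf d=\mathsf{ab}+(\zeta\mathsf d-\mathsf{ab})$ shows that $Q^{-1}$ is the sum of all monomials in $\mathsf a,\mathsf b$, with every factor $\mathsf{ab}$ replaced by $\zeta\mathsf d$. So $\Sigma$ and $\Sigma'$ are the values of $\lambda$ on the $(i,j)$ parts of $(1-\mathsf b)Q^{-1}$ and $Q^{-1}(1-\mathsf a)$.

Let $Q_a$ and $Q_b$ be the images of $Q$ under $\mathsf a\mapsto q\mathsf a$ and $\mathsf b\mapsto q\mathsf b$ respectively. Both substitutions multiply $\mathsf d$ by $q$. The relations give
$$Q(\mathsf a-q\mathsf c)=(\mathsf a-\mathsf c)Q_b,\qquad(\mathsf b-q\mathsf c)Q=Q_a(\mathsf b-\mathsf c),\qquad \mathsf dQ_b=Q_a\mathsf d.$$
For the first, use $(1-\mathsf b)(\mathsf a-q\mathsf c)=(\mathsf a-\mathsf c)(1-q\mathsf b)$. The second is its mirror image. Expanding $Q_b$ and $Q_a$ also gives
$$\mathsf a-q\mathsf c=1-q\mathsf b-Q_b+q(1-\zeta)\mathsf d,\qquad \mathsf b-q\mathsf c=1-q\mathsf a-Q_a+q(1-\zeta)\mathsf d.$$
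Therefore
$$\begin{aligned}(1-\mathsf b)Q^{-1}-Q^{-1}(1-\mathsf a)&=Q^{-1}(\mathsf a-\mathsf c)-(\mathsf b-\mathsf c)Q^{-1}\\&=(\mathsf a-q\mathsf c)Q_b^{-1}-Q_a^{-1}(\mathsf b-q\mathsf c)\\&=(1-q\mathsf b)Q_b^{-1}-Q_a^{-1}(1-q\mathsf a).\end{aligned}$$
Applying $\lambda$ in bidegree $(i,j)$ gives $\Sigma-\Sigma'=q^j\Sigma-q^i\Sigma'$, as required. ∎

Let $n_l$ denote the number of letters of level $l$, and define
$$A=\sum_{\substack{\sigma\text{ admissible}\\ \sigma_1\le N,\ \min\sigma<N}}\frac{\operatorname{wt}(\sigma)\rho_0(\sigma)}{[n_0]}.$$
The *$(n,m,k)$-part* of a series consists of its terms of degree $n$ in $x_1,\dots,x_{N-1}$, degree $m$ in $x_N$ and degree $k$ in $s$, with $x_N=s=1$.

**Proposition 5.** The enumerator of $\mathrm{SQ}(m,n)^{*k}$ is $[n]$ times the $(n,m,k)$-part of $A$.

*Proof.* Fix a content that occurs for some shift. Its occupied levels form an interval starting at $0$, since levels increase by at most one along a word. Let $A_h=\sum q^{\operatorname{inv}}\rho_0$, summed over admissible words of this content with first level $\le h$ and last level $\ge h$.

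Restrict such a word to the levels $l,l+1$. The restriction is admissible and has the same rises into level $l+1$. It starts with a lower letter if $l\ge h$, and ends with an upper letter if $l<h$.

Conversely, such two-level words, if they agree on common levels, come from a unique word. Start with level $h$. For $l=h,h+1,\dots$, insert each run of level $l+1$ directly after the preceding letter of level $l$. Then, for $l=h-1,\dots,0$, insert each run of level $l$ directly before the following letter of level $l+1$. Admissibility forces these placements.

Apply Lemma 4(a) to the levels $l,l+1$ with $\zeta=1+st^{-l-1}$, summing from the extreme levels towards $h$. This gives
$$A_h=\Big(\sum_\alpha q^{\operatorname{inv}\alpha}\Big)\prod_{l<h}U'_l\prod_{l\ge h}U_l,$$
where $\alpha$ runs over the arrangements of level $h$. Lemma 4(b) now gives $A_{h+1}/[n_{h+1}]=A_h/[n_h]$.

Let $n_l^+$ count the positive labels of level $l$. The letter $N(h+1)$ cannot directly follow a letter of lower level, so the word starts with it exactly when $\alpha$ does. By Lemma 3(b), excluding these words multiplies $A_h$ by $[n_h^+]/[n_h]$. Including the last term of dinv, the total for this content is
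$$\sum_hq^{n_0^++\dots+n_{h-1}^+}[n_h^+]\frac{A_0}{[n_0]}=[n]\frac{A_0}{[n_0]}.\qquad∎$$

### 4.3. Moving a cut

Fix $p$. Among admissible words with first letter less than $p$, call two *equivalent* if they agree after all copies of $p$ are deleted.

**Lemma 6.** On an equivalence class, $\operatorname{cr}_c$ is constant for $c\le p-N$ and for $c\ge p+N-1$. Summing over the class,
$$(-sx_p)_{R_p}\sum\operatorname{wt}(\sigma)(1+s)^{\operatorname{cr}_{p-1}\sigma}=(-sx_p)_{L_p}\sum\operatorname{wt}(\sigma)(1+s)^{\operatorname{cr}_p\sigma}.$$

*Proof.* Call a letter *low* if it is $\le p-N$, and *high* if it is $\ge p+N$. Letters in $(p-N,p)$ have *type $a$*, and letters in $(p,p+N)$ have *type $b$*. If all letters are low, the claim is trivial. Otherwise, the first letter that is not low has type $a$.

Each letter of type $a$ or $b$ is followed by a *gap*, extending to the next such letter or to the end of the word. We treat the end as having type $a$. By admissibility, a gap consists of high letters, then a run $p^j$, then low letters. It has no high letters if its left boundary has type $a$. It has no low letters if its right boundary has type $b$.

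The class is obtained by varying the exponents $j\ge0$ independently. The only restriction is that $j=0$ may be forbidden in a gap of type $ab$. These changes affect no step starting at a low letter or ending at a high one. This proves the first claim.

Each $p$ in a gap has weight $\theta=x_pq^i$, where $i$ is the number of $b$'s to its left plus the number of $a$'s to its right. The contributions of a gap to $(\operatorname{cr}_{p-1},\operatorname{cr}_p)$ are
$$aa:(\chi(j>0),0),\qquad bb:(0,\chi(j>0)),\qquad ab:(1,1),\qquad ba:(0,0).$$
Since $1+(1+s)\theta/(1-\theta)=(1+s\theta)/(1-\theta)$, the first sum divided by the second is
$$\prod_{aa}(1+s\theta)\Big/\prod_{bb}(1+s\theta).$$
Along the word, $i$ performs a walk from $L_p$ to $R_p$, going down at each $a$ and up at each $b$. Its first step is down. So at height $i$, the number of $aa$ gaps minus the number of $bb$ gaps equals the number of steps $i+1\to i$ minus the number of steps $i\to i+1$. This is $\chi(i<L_p)-\chi(i<R_p)$. The ratio is therefore $(-sx_p)_{L_p}/(-sx_p)_{R_p}$. ∎

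**Proposition 7.** $\displaystyle A=\sum_{\min g<N}\kappa(g)x^g\prod_{p\ge1}(-sx_p)_{R_p}$.

*Proof.* Let $j\ge1$, and fix the multiplicities of all letters other than $p_l=j+lN$, $l\ge1$. Move each cut from $p_l-1$ to $p_l$, one at a time, using Lemma 6 with $st^{-l}$ in place of $s$. The lemma applies because $\sigma_1\le N<p_l$, and the other cuts lie in the ranges where cr is constant. Only finitely many $l$ matter.

We have $st^{-l}x_{p_l}=sx_j$ and $R_{p_l}=L_{p_{l+1}}$, so the ratios telescope. Summing over admissible words with $\sigma_1\le N$ and the fixed multiplicities,
$$\sum\operatorname{wt}(\sigma)\rho_{j-1}(\sigma)=(-sx_j)_{R_j}\sum\operatorname{wt}(\sigma)\rho_j(\sigma).$$
The quantities $n_0,R_1,\dots,R_{j-1}$ and the condition $\min\sigma<N$ depend only on the fixed multiplicities. We may therefore apply this identity to $A$ for $j=1,2,\dots$ in turn. On words of bounded length, $\rho_j=1$ for large $j$. Lemma 3(b) with $c=N$ completes the proof. ∎

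**Proposition 8.** For independent variables $x_1,x_2,\dots$,
$$\sum_{g\ne0}\kappa(g)x^g\prod_{p\ge1}(-sx_p)_{R_p}=\sum_{g\ne0}\kappa(g)x^g\prod_{p\ge1}(-sx_p)_{L_p}.$$

*Proof.* Lemmas 3 and 6 did not use the relation $x_{p+N}=tx_p$. Let
$$Z_c=\sum_\sigma\frac{\operatorname{wt}(\sigma)(1+s)^{\operatorname{cr}_c\sigma}}{[\text{multiplicity of }\sigma_1]},$$
summed over admissible words that begin with their smallest letter. By Lemma 3(b), $Z_0=\sum\kappa(g)x^g$. Also $Z_c\to Z_0$ coefficientwise as $c\to\infty$.

Define linear operators by $\mathsf R_px^g=(-sx_p)_{R_p}x^g$ and $\mathsf L_px^g=(-sx_p)_{L_p}x^g$. We claim that
$$\mathsf R_pZ_{p-1}=\mathsf L_pZ_p.\tag{10}$$
Fix the exponents of the variables other than $y=x_p$. They form a content $g$ with $g_p=0$. If $g$ has a letter below $p$, then (10) follows from Lemma 6. Otherwise $L_p=0$ and $\operatorname{cr}_{p-1}=0$. If also $R_p=0$, then $\operatorname{cr}_p=0$ and (10) is trivial.

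It remains to treat the case where $g$ has no letter below $p$ and $R=R_p>0$. Add $i\ge0$ copies of $p$ to $g$. The factors of $\kappa$ indexed by $p,\dots,p+N-1$ multiply to
$$\frac{(1-q)(q^{i+1})_{R-1}}{\prod_{p<p'<p+N}(q)_{g_{p'}}},$$
and the other factors do not depend on $i$. So $\kappa$ is multiplied by $C(R,i)$. The left side of (10) is thus $\kappa(g)x^gf(y)$, where $f(y)=(-sy)_R/(y)_R$.

On the right side, words without $p$ contribute $\kappa(g)x^g$. A word beginning with $p$ arises from an admissible word of content $g$ with first letter less than $p+N$. One inserts runs of $p$ before the $R$ letters less than $p+N$ and at the end, with the first run nonempty. By Lemma 3(b), before division by the multiplicity these words contribute
$$[R]\,\kappa(g)x^g\,\frac{(1+s)y\,(-sqy)_{R-1}}{(y)_{R+1}}=\kappa(g)x^g\,\frac{f(y)-f(qy)}{1-q}.$$
Dividing the coefficient of $y^i$ by $[i]$ gives $\kappa(g)x^g(f(y)-1)$. This proves (10).

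For $p'<p$, the operators $\mathsf R_p$ and $\mathsf L_{p'}$ commute. Hence
$$\mathsf R_c\cdots\mathsf R_1Z_0=\mathsf L_1\cdots\mathsf L_cZ_c.$$
In these orders, each operator reads only exponents that have not yet been changed. Letting $c\to\infty$ gives the result. ∎

### 4.4. Conclusion

For $j\ge1$ and $c\ge0$ define
$$P_j=\sum_{\min g=j}\kappa(g)x^g\prod_p(-sx_p)_{L_p},\qquad V_c=\sum_{c<\min g\le c+N}\kappa(g)x^g\prod_{p>c}(-sx_p)_{R_p}.$$
Let $V_c'$ be the part of the sum $V_c$ with $\min g=c+N$.

In Proposition 8, take the terms divisible by $x_1$. On the right they form $P_1$. On the left they form $V_0-(V_1-V_1')$. Translating the indices gives
$$V_{c-1}-V_c=P_c-V'_c\qquad(c\ge1).\tag{11}$$

Now impose $x_{p+N}=tx_p$ again. Restrict to total degree $d=n+m$ in $x$ and degree $k$ in $s$. Then $P_{c+N}=t^dP_c$ and $V_N=t^dV_0$. Since $R_p=L_{p+N}$, we also have $V'_c=t^{-k}P_{c+N}$. Equation (11) and Proposition 7 become
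$$V_{c-1}-V_c=(1-t^{d-k})P_c,\qquad A=V_0-t^{-k}P_N.\tag{12}$$

Next we identify the sums of the $P_j$. Each coefficient in Propositions 1 and 2 is a polynomial in $v=q^r$, so both hold for an indeterminate $v$. In positive degree, divide by $[r]=(1-v)/(1-q)$ and let $v\to1$. The power sum expansion gives $e_n[X[r]]/[r]\to\omega(p_n)/[n]$, and $C(r,i)/[r]\to1/[i]$ for $i\ge1$. Taking the coefficient of $u^{d-k}$, where $d-k\ge1$, gives two facts.

1. The sum $P_1+\dots+P_N=\frac1{[d]}\Delta_{e_{d-k}}\omega(p_d)$ is symmetric in $x_1,\dots,x_N$.
2. The $(n,m,k)$-part of $P^\circ=P_1+\dots+P_{N-1}$ is $\frac1{[n]}\Delta_{h_m}\Delta_{e_{n-k}}\omega(p_n)$.

Summing (12) over $c=1,\dots,N$ gives $(1-t^d)V_0=(1-t^{d-k})(P_1+\dots+P_N)$. So $V_0$ is symmetric, and
$$V_{N-1}=V_0(x_N,tx_1,\dots,tx_{N-1})=V_0(tx_1,\dots,tx_{N-1},x_N).$$
Pass to $(n,m,k)$-parts, where this reads $V_{N-1}=t^nV_0$. Summing (12) over $c<N$, and separately taking $c=N$, we obtain
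$$(1-t^n)V_0=(1-t^{d-k})P^\circ,\qquad (t^n-t^d)V_0=(1-t^{d-k})P_N.$$
Consequently
$$A=V_0-t^{-k}P_N=\frac{1-t^{n-k}}{1-t^{d-k}}\,V_0=\frac{[n-k]_t}{[n]_t}\,P^\circ.$$
Multiply by $[n]$ and apply Proposition 5 and fact 2. This is Theorem C in $N-1$ variables. Since $N$ is arbitrary, the proof is complete. ∎

## References

- [BGLQZ] H. Bai, F. Gu, Z. Lin, D. Qiu, M. Zhang, *A proof of the Theta conjecture*, arXiv:2611.12451.
- [BHMPS] J. Blasiak, M. Haiman, J. Morse, A. Pun, G. Seelinger, *A proof of the extended Delta conjecture*, Forum Math. Pi 11 (2023), e6.
- [CM] E. Carlsson, A. Mellit, *A proof of the shuffle conjecture*, J. Amer. Math. Soc. 31 (2018).
- [DI] M. D'Adderio, A. Iraci, *Parallelogram polyominoes, partially labelled Dyck paths, and the Delta conjecture*, arXiv:1711.03923.
- [DIV1] M. D'Adderio, A. Iraci, A. Vanden Wyngaerd, *The Schröder case of the generalized Delta conjecture*, arXiv:1807.05413.
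- [DIV2] M. D'Adderio, A. Iraci, A. Vanden Wyngaerd, *The Delta square conjecture*, arXiv:1808.00582.
- [DIV3] M. D'Adderio, A. Iraci, A. Vanden Wyngaerd, *Theta operators, refined Delta conjectures, and coinvariants*, arXiv:1906.02623.
- [DM] M. D'Adderio, A. Mellit, *A proof of the compositional Delta conjecture*, Adv. Math. 402 (2022), 108342.
- [DR] M. D'Adderio, M. Romero, *New identities for Theta operators*, arXiv:2012.06402.
- [GM] A. Garsia, A. Mellit, *Five-term relation and Macdonald polynomials*, J. Combin. Theory Ser. A 163 (2019).
- [GW] A. Garbali, M. Wheeler, *Modified Macdonald polynomials and integrability*, Comm. Math. Phys. 374 (2020).
- [HL] J. Haglund, N. Loehr, *A conjectured combinatorial formula for the Hilbert series for diagonal harmonics*, Discrete Math. 298 (2005).
- [HRW] J. Haglund, J. Remmel, A. Wilson, *The Delta conjecture*, Trans. Amer. Math. Soc. 370 (2018).
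- [HS] J. Haglund, E. Sergel, *Schedules and the Delta conjecture*, arXiv:1908.04732.
- [LR] N. Loehr, J. Remmel, *Conjectured combinatorial models for the Hilbert series of generalized diagonal harmonics modules*, Electron. J. Combin. 11 (2004).
- [M] I. G. Macdonald, *Affine Hecke Algebras and Orthogonal Polynomials*, Cambridge University Press, 2003.
- [S] E. Sergel, *A proof of the square paths conjecture*, J. Combin. Theory Ser. A 152 (2017).
- [Sq] *The $(km,kn)$-square paths theorem*, arXiv:2610.16353.
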